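\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Nn}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ep}{\epsilon}

\title[Closed geodesics and Killing fields]{On the minimal number of closed geodesics on Finsler manifolds with a Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Finsler manifold of dimension $n\ge2$ with an infinite isometry group carries at least $n$ prime closed geodesics. Nothing is assumed about the topology, the curvature, the Morse indices or the non-degeneracy of closed geodesics. The bound is sharp on even-dimensional spheres, where it establishes the Katok--Anosov conjecture for every metric with a non-zero Killing field. If there are only finitely many prime closed geodesics, then at least $n$ of them have a Floquet multiplier of irrational angle, and at least two are irrationally elliptic.
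\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

We study how few closed geodesics a Finsler manifold can have. All manifolds are closed and connected. Finsler metrics are smooth off the zero section and strongly convex, and need not be reversible. A closed geodesic is \emph{prime} if it is not an iterate of a shorter one. We write $\Nn(M,F)$ for the number of prime closed geodesics up to shifts of the parameter, and $P_c$ for the linearized Poincar\'e map of $c$. An eigenvalue of $P_c$ is called \emph{irrational} if it lies on the unit circle and is not a root of unity. We call $c$ \emph{irrationally elliptic} if $P_c$ is diagonalizable over $\C$ and has only irrational eigenvalues.

Katok \cite{Kat} found metrics on $S^n$ with exactly $2[\frac{n+1}2]$ prime closed geodesics; see also \cite{Zil}. The \emph{Katok--Anosov conjecture} \cite{Ano} says that no metric does better:
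\begin{equation}\label{conj}
\Nn(S^n,F)\ge 2\left[\frac{n+1}{2}\right].
\end{equation}
For $n=2$ this is a theorem of Bangert and Long \cite{BaL}. For arbitrary metrics in higher dimensions, the available results give two closed geodesics, and only on special manifolds \cite{LD,DL,DLiW}. Infinitude has recently been announced for Riemannian metrics on spheres and projective spaces \cite{OAI,CDZ}, by arguments that use reversibility.

The lower bounds that grow with $n$ have required conditions on the curvature or on Morse indices. When all closed geodesics and their iterates are non-degenerate, Wang \cite{Wan} proved \eqref{conj} under the pinching $(\frac{\lambda}{\lambda+1})^2<K\le1$, where $K$ is the flag curvature and $\lambda$ the reversibility. Duan, Long and Wang \cite{DLW} weakened the pinching to an index condition. Degenerate metrics are harder. Under the same pinching, Dong and Duan \cite{DD} obtain $n/2+1$ closed geodesics for even $n\ge4$. Duan and Xie \cite{DX} obtain $n$ closed geodesics for $n\ge4$, provided that
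\begin{equation}\label{pinch}
\left(\frac{2n-3}{n-1}\right)^2\left(\frac{\lambda}{\lambda+1}\right)^2<K\le1 .
\end{equation}
The parallel result of \c{C}ineli, Ginzburg and G\"urel \cite{CGG} for star-shaped hypersurfaces assumes dynamical convexity. In all these works the hypothesis is used to control the indices of iterates.

\subsection{Main results}

We replace such hypotheses by a single continuous symmetry. The isometry group of $(M,F)$ is a compact Lie group acting smoothly (cf.\ \cite{MT}). It is therefore infinite if and only if there is a non-zero Killing field, and in this case it contains a circle.

\begin{theorem}\label{main}
Let $(M,F)$ be a closed Finsler manifold of dimension $n\ge2$ with an infinite isometry group. Then $\Nn(M,F)\ge n$.
\end{theorem}

Katok's metrics are invariant under a torus. So the bound is attained on $S^n$ for even $n$, and we obtain the following.

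\begin{corollary}
For even $n$, the Katok--Anosov conjecture holds for every Finsler metric on $S^n$ with a non-zero Killing field.
\end{corollary}

The proof also gives information about stability.

\begin{theorem}\label{stab}
In the setting of Theorem \ref{main}, suppose that $\Nn(M,F)<\infty$. Then at least $n$ prime closed geodesics have an irrational eigenvalue. In particular, at least $n$ of them are non-hyperbolic.
\end{theorem}

\begin{theorem}\label{ell}
In the setting of Theorem \ref{main}, suppose that $\Nn(M,F)<\infty$. Then at least two prime closed geodesics are irrationally elliptic.
\end{theorem}

For comparison, on spheres satisfying \eqref{pinch} with finitely many prime closed geodesics, \cite{DX} gives $2[\frac n2]-1$ non-hyperbolic ones and $n-2$ with an irrational eigenvalue. Neither \eqref{pinch} nor our hypothesis implies the other. We do not settle \eqref{conj} for metrics with a finite isometry group, and on odd-dimensional spheres our bound is one less than the conjectured number.

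A Killing field $Z$ produces some closed geodesics at once, from the critical points of $F(\pm Z)$. There may be only two of these. This happens for a Katok metric when $Z$ rotates a single coordinate plane. All the other closed geodesics then lie in the fixed sphere $S^{n-2}$, on which the symmetry acts trivially. The difficulty is to find such geodesics. Earlier results based on symmetry include the bound $n$ for $K$-contact manifolds of dimension $2n-1$ \cite{Ruk,GNT}, where the whole flow lies in a torus action, and Xu's study of spheres of constant flag curvature \cite{Xu}.

\subsection{Outline of the proof}

Let $\psi$ be an isometric circle action generated by $Z$, and suppose that $\Nn(M,F)<\infty$. Following Grove \cite{Gro}, we consider geodesics that close up after applying $\psi^\theta$. They are the critical points of a function $f_\theta$. For rational $\theta$ they are closed, so the critical set is known for a dense set of parameters. The orbit $c_0$ through a maximum of $F(Z)$ is critical for every $\theta>0$, and it is the basis of our count.

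First, we show that this maximum is transversally non-degenerate (Section 3 and Lemma \ref{top}). The statement is related to the theorems of Hingston \cite{Hin} and Ginzburg \cite{Gin} on totally degenerate extrema, but here only some directions need be degenerate. We average out the other directions, in the spirit of Kruskal \cite{Kru}, with an error bounded by a high power of the energy. Equivariant localization then reduces the problem to the linking argument of Hofer and Zehnder \cite{HZ}. Localization along a filtration is also used in \cite{She,CGG}.

Second, $c_0$ now has $n-1$ positive frequencies, and its index jumps by $2l$ when $\theta$ crosses a resonance of $l$ of them. Index jumps yield multiplicity in the bifurcation theory of Fadell and Rabinowitz \cite{FR}. We have two commuting symmetries, the shift of the parameter and $\psi$, and this lets us count closed geodesics. Each closed geodesic defines a character that annihilates its critical module. A divisibility argument of the kind found in \cite{CS,AB} shows that the jump requires $l$ further closed geodesics (Proposition \ref{jump}).

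Finally, rationally independent frequencies lead to different closed geodesics. Together with $c_0$ this makes $n$.

\section{Critical point theory for invariant geodesics}

\subsection{A finite-dimensional model}

Fix a non-trivial isometric action $\psi$ of $S^1=\R/\Z$ on $M$, with generator $Z$, and put
\[
\ell=\max F(Z),\qquad \ell'=\max F(-Z).
\]
The lifted actions on $TM$ and $T^*M$ are also denoted by $\psi$, and their generator by $\hat Z$. Let $\phi^t$ be the geodesic flow on $TM\setminus0$ and $\Gamma$ its generator. A \emph{$\theta$-geodesic} is a non-constant geodesic $\gamma:\R\to M$ with $\gamma(t+1)=\psi^\theta\gamma(t)$. Equivalently, $\dot\gamma(0)$ is a fixed point of $\psi^{-\theta}\phi^1$. For $\theta\in\Q$, every $\theta$-geodesic is periodic.

Given $A>0$, take an odd prime $p$ such that $A/\sqrt p$ is smaller than the injectivity radius. For $x=(x_i)_{i\in\Z_p}\in M^p$ set
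\[
E_\theta(x)=p\sum_i d\big(x_i,\psi^{\theta/p}x_{i+1}\big)^2,\qquad f_\theta=\sqrt{E_\theta}-\theta\ell .
\]
These functions are invariant under the action $((j,\sigma)x)_i=\psi^\sigma x_{i+j}$ of $G=\Z_p\times S^1$. The triangle inequality gives
\begin{equation}\label{mono}
f_{\theta'}\le f_\theta\le f_{\theta'}+(\ell+\ell')(\theta'-\theta)\qquad\text{for }\theta\le\theta'.
\end{equation}

We use the following standard properties of broken geodesics (cf.\ \cite{Gro,Rad}). On $\{E_\theta<A^2\}$ the function $E_\theta(x)$ is $C^1$ in $(\theta,x)$. Its critical points with value $T^2>0$ correspond bijectively to the $\theta$-geodesics of speed $T$, through $x_i=\psi^{-i\theta/p}\gamma(i/p)$. The element $(j,\sigma)$ acts on their initial vectors as $\psi^{\sigma-j\theta/p}\phi^{j/p}$. Near such a point $E_\theta$ is smooth. Its Hessian is, up to a positive factor, the restriction of the index form of $\gamma$ to broken Jacobi fields, and the index form is positive on their orthogonal complement. Hence the two forms have the same index and null space.

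In Sections 2 and 4, cohomology has coefficients in $\mathbb F_p$. For an isolated invariant critical circle $O$ of an invariant function $f$, with value $a$, the \emph{critical module} is
\[
C^*(f,O)=H^*_G\big(\{f<a\}\cup O,\{f<a\}\big).
\]
Suppose that $a$ is the only critical value in $[a,b]$, where $b>a$, and that the critical set at this level consists of finitely many such circles. Then restriction gives an isomorphism (cf.\ \cite[Chapter I]{Cha})
\begin{equation}\label{dec}
H^*_G\big(\{f<b\},\{f<a\}\big)\cong\bigoplus_O C^*(f,O).
\end{equation}

\subsection{Critical modules of closed geodesics}

In this subsection and in Section 4 we assume
\[
\textbf{(F)}\qquad \Nn(M,F)<\infty .
\]
Let $c$ be a prime closed geodesic of unit speed and length $L=L(c)$. By (F), the connected group $S^1$ maps $c$ to itself up to a shift. Thus
\[
\psi^\sigma c(t)=c(t+J\sigma),\qquad J=J(c)=kL\in[-\ell',\ell],\qquad k\in\Z .
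\]
We call $J$ the \emph{slope} of $c$. The curves $t\mapsto c(s+Tt)$ are $\theta$-geodesics exactly when
\begin{equation}\label{line}
T=J\theta+mL>0\qquad\text{for some } m\in\Z .
\end{equation}
If $T<A$, they form the critical circle
\[
O(c,m)=\big\{(c(s+imL/p))_i : s\in\R/L\Z\big\}.
\]
This circle does not depend on $\theta$, and $f_\theta=(J-\ell)\theta+mL$ on it. For rational $\theta$ there are no other critical points with $0<E_\theta<A^2$.

On the space of normal Jacobi fields of $c$ we have $P=P_c=d\phi^L$ and the one-parameter group $U_\sigma=d(\psi^\sigma\phi^{-J\sigma})$. They commute, and $U_1=P^{-k}$. The null space of $O(c,m)$ is the sum of its tangent line and
\[
N_\theta=\ker(P^m-U_\theta).
\]
We say that $O(c,m)$ is \emph{resonant at $\theta$} if the group $U$ acts non-trivially on $N_\theta$.

\begin{lemma}\label{res}
{\rm(i)} The parameters at which $O(c,m)$ is resonant lie in finitely many arithmetic progressions.

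{\rm(ii)} If $O(c,m)$ is not isolated in the critical set of $f_\theta$, then $\theta\notin\Q$ and $P_c$ has an irrational eigenvalue.
\end{lemma}

\begin{proof}
On $N_\theta$ we have $U_{m+k\theta}=P^{-km}P^{km}=1$, and $m+k\theta=T/L>0$. So $U$ is periodic on $N_\theta$. In the resonant case, $N_\theta\otimes\C$ contains a common eigenvector on which $P=\mu$ and $U_\sigma=e^{2\pi i\rho\sigma}$, with $\rho\in\R\setminus\{0\}$. Then
\begin{equation}\label{eig}
\mu^m=e^{2\pi i\rho\theta},\qquad \mu^{-k}=e^{2\pi i\rho}.
\end{equation}
There are only finitely many pairs $(\mu,\rho)$, which proves (i).

For (ii), take fixed points $v_j$ of $\psi^{-\theta}\phi^1$ that lie off the circle and converge to a point $v$ on it. By (F) and \eqref{line}, the corresponding geodesics are not periodic for large $j$. Hence $\theta\notin\Q$.

The vector field $Y=k\Gamma-(m+k\theta)\hat Z$ vanishes at $v$. It does not vanish at $v_j$, since that would make the geodesic periodic. Its time-one map is $(\psi^{-\theta}\phi^1)^k$. So the $Y$-orbits of the $v_j$ are $1$-periodic and shrink to $v$, and in a chart their velocities have mean zero. Let $e$ be a limit of $Y(v_j)/|Y(v_j)|$. Then $e$ is a non-zero vector fixed by $d(\psi^{-\theta}\phi^1)$, and its mean under the linearized flow of $Y$ is zero. This flow fixes $\Gamma(v)$ and acts on $N_\theta$ as $U_{-(m+k\theta)s}$. Therefore the circle is resonant.

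Since $(m,k)\ne(0,0)$, \eqref{eig} gives $|\mu|=1$. If $\mu$ were a root of unity, both $\rho$ and $\rho\theta$ would be rational, which is impossible.
\end{proof}

Let $u_1,u_2\in H^2(BG)$ be the Euler classes of the standard characters of $\Z_p$ and $S^1$. The element $(j,\sigma)$ rotates $O=O(c,m)$ by $jm/p+k\sigma$ turns. Accordingly we put
\[
\chi_O=mu_1+ku_2 .
\]

\begin{lemma}\label{char}
Let $O=O(c,m)$ be an isolated critical circle of $f_\theta$, with $\chi_O\ne0$.

{\rm(i)} The class $\chi_O$ annihilates $C^*(f_\theta,O)$.

{\rm(ii)} If $O$ is not resonant at $\theta$, then every $\chi=m'u_1+k'u_2$ that is not a multiple of $\chi_O$ acts injectively on $C^*(f_\theta,O)$.
\end{lemma}

\begin{proof}
The space $O$ is the unit circle of the character with Euler class $\chi_O$. So $\chi_O$ vanishes on an invariant tubular neighbourhood of $O$, and (i) follows by excision.

For (ii), let $H\subset G$ be the subgroup of order $p$ generated by $(k,-m/p)$. It fixes $O$. Its generator acts on $N_\theta$ as $U_{-(m+k\theta)/p}$, hence trivially. Thus, along $O$, the Hessian is non-degenerate in the directions normal to the fixed manifold $(M^p)^H$. The equivariant Morse lemma with parameters writes $f_\theta$ near $O$ as its restriction to $(M^p)^H$ plus a non-degenerate quadratic form on the normal bundle. The negative subbundle has an invariant complex structure, because $H$ is central, has odd order and fixes no non-zero normal vector. By the Thom isomorphism, $C^*(f_\theta,O)$ is a shift of $H^*_G(X,X')$ for a pair on which $H$ acts trivially.

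We finish as in \cite[\S13]{AB}. The multiplication $H\times G\to G$ induces a split injection
\[
H^*_G(X,X')\longrightarrow H^*(BH)\otimes H^*_G(X,X').
\]
It turns $\chi$ into $(m'k-k'm)\,w\otimes1+1\otimes\chi$, where $w$ generates $H^2(BH)$. Since $m'k-k'm\ne0$ in $\mathbb F_p$, this class acts injectively, as one sees from the terms of highest degree in the first factor.
\end{proof}

\section{Periodic orbits near a degenerate minimum}

Let $\omega=d\beta$ be the standard symplectic form on $\R^{2d}=\C^d$, and define $X_h$ by $\iota_{X_h}\omega=-dh$. Periods need not be minimal. In this section (co)homology has rational coefficients.

\begin{theorem}\label{local}
Let $h$ be smooth near $0$, with $h(0)=0$ and $h>0$ elsewhere, and let $h_0>0$. Suppose that
\begin{equation}\label{irr}
T\big(h_0+h(x)\big)-\int_x\beta\ \notin\ \Q
\end{equation}
for every $T>0$ and every non-constant $T$-periodic orbit $x$ of $X_h$ in some neighbourhood of $0$. Then the Hessian of $h$ at $0$ is positive definite.
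\end{theorem}

\subsection{An approximate symmetry}

Let $Q\ge0$ be the Hessian at $0$. The linearization $iQ$ of $X_h$ has the same non-zero eigenvalues as the skew-symmetric operator $Q^{1/2}iQ^{1/2}$, so its spectrum is purely imaginary. Let $S$ be its semisimple part and $\T$ the closure of $\{e^{tS}\}$. This is a compact torus, possibly trivial.

\begin{lemma}\label{avg}
For every $N$ there are Darboux coordinates centred at $0$ in which $\T\subset U(d)$ and
\[
|h(\tau x)-h(x)|\le C\,h(x)^N\qquad\text{for all $\tau\in\T$ and all small $x$}.
\]
\end{lemma}

The error is bounded by a power of $h$ and not merely of $|x|$. This matters when $h$ is flat in some direction.

\begin{proof}
Write $X=X_h$ and introduce a parameter $y\in\R^{2d}$. The vector field $\cX=(X(x)+y)\cdot\partial_x$ preserves
\begin{equation}\label{inv}
y,\qquad h(x)-\omega(y,x),\qquad \omega\wedge dy_1\wedge\dots\wedge dy_{2d}.
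\end{equation}
In the coordinates $x$ and $\zeta=X(x)+y$ it reads
\[
\cX=\cX_0+\zeta\cdot\partial_x,\qquad \cX_0=(DX(x)\zeta)\cdot\partial_\zeta .
\]
For small $x$, the eigenvalues of $DX(x)$ form clusters around those of $S$. Let $S(x)$ act on the spectral subspace of each cluster by the corresponding eigenvalue of $S$. Then $\zeta\mapsto e^{tS(x)}\zeta$ extends to a smooth $\T$-action that preserves $\cX_0$.

Grade tensor fields by their homogeneity under $\zeta\mapsto s\zeta$. The action preserves the grading, $\cX_0$ has degree $0$, and $\zeta\cdot\partial_x$ has degree $1$. The tensor fields of a given type and degree are the sections of a vector bundle of finite rank over the $x$-space. Both $\T$ and the Lie derivative $L_{\cX_0}$ act fibrewise on it. Over $x=0$, the semisimple part of $L_{\cX_0}$ is the generator of a dense subgroup of $\T$. Hence, for small $x$ and in any finite range of degrees, $L_{\cX_0}$ is invertible on fields of zero $\T$-average.

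This has two consequences. First, for any $r$, the usual normal form procedure applies: time-one maps of fields of degrees $1,\dots,r$ conjugate $\cX$ to a field whose terms of degree at most $r$ are invariant. Second, if $\cX$ preserves a function or a differential form, then in the new coordinates its zero-average part has no terms of degree at most $r$. Indeed, the lowest such term would be annihilated by $L_{\cX_0}$.

Call a function or tensor field \emph{negligible} if its coefficients lie in a high power of the ideal $(\zeta)$. This power tends to infinity with $r$, and each operation below lowers it by a bounded amount. We have found a $\T$-action that fixes $\{\zeta=0\}$ and preserves the objects \eqref{inv} up to negligible terms. Its linearized generator at the origin commutes with the linearization of $\cX$ and differs from it by a nilpotent operator. So it is the semisimple part of that linearization.

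Let $\bar y$ be the average of $y$. After conjugation by $(x,y)\mapsto(x,\bar y)$, the action preserves $y$ exactly. Restrict it to $\{y=0\}$, where $\zeta=X(x)$. We obtain an action near $0\in\R^{2d}$ with linear part $\T$, which preserves $h$ and $\omega$ up to negligible terms.

Let $\bar\omega$ be the average of $\omega$. The form $\eta=\omega-\bar\omega$ is closed and negligible, and has average zero. By Cartan's formula, each $\eta-\tau^*\eta$ has a negligible primitive. Averaging over $\tau$ gives one for $\eta$. Moser's method now yields a local diffeomorphism relating $\omega$ and $\bar\omega$ that is generated by negligible vector fields. Conjugating by it makes the action symplectic, and we still have $|h(\tau x)-h(x)|\le C|X(x)|^{2N}$ if $r$ is large enough.

Since $h\ge0$, we have $|X|^2\le Ch$ near $0$. The equivariant Darboux theorem makes the action linear and unitary.
\end{proof}

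\subsection{The reduced action functional}

For a loop $x=\sum_j x_je^{2\pi ijt}$ and a function $H$ on $\C^d$, put
\[
\mathcal A_H(x)=\pi\sum_j j|x_j|^2-\int_0^1H(x)\,dt .
\]
Suppose that $\nabla H$ is $\Lambda$-Lipschitz, with $\Lambda$ a positive integer, and that $H=\frac{3\pi}2|x|^2$ outside a compact set. Let $V$ be the space of loops with modes $|j|\le\Lambda$, with the $L^2$-norm and the orthogonal projection $\Pi$. The functional $\mathcal A_H$ is strongly convex in the modes $j>\Lambda$ and strongly concave in the modes $j<-\Lambda$. The saddle point reduction of Amann and Zehnder \cite{AZ} gives a $C^1$ function on $V$,
\begin{equation}\label{az}
\Phi_H(v)=\min_{\xi^+}\max_{\xi^-}\mathcal A_H(v+\xi^++\xi^-),
\end{equation}
where $\xi^\pm$ range over these two sets of modes. The saddle point $x=x(v)$ is unique, and
\begin{equation}\label{grad}
-i\dot x-\nabla H(x)=\nabla\Phi_H(v).
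\end{equation}
So the critical points of $\Phi_H$ correspond to the $1$-periodic orbits of $X_H$, and the critical values are their actions. By \eqref{grad}, $\nabla\Phi_H$ differs from an invertible linear map by a bounded one, so the Palais--Smale condition holds. By \eqref{az}, the map $H\mapsto\Phi_H$ reverses order and is $1$-Lipschitz for the supremum norm.

We will repeatedly use the following \emph{sandwich principle}. If $X_1\subset X_2\subset X_3\subset X_4$, and the inclusions $X_1\subset X_3$ and $X_2\subset X_4$ induce isomorphisms in homology, then so does $X_2\subset X_3$.

\subsection{Proof of Theorem \ref{local}}

Suppose that $Q$ is degenerate. Then the fixed space $W=\ker S$ of $\T$ is a non-zero complex subspace. Use Lemma \ref{avg} with $N=20$. Fix a closed ball $B$ about $0$, of radius less than $1$, on which that lemma and \eqref{irr} hold. Below, $\ep>0$ is small and all constants are independent of $\ep$.

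Choose a smooth concave function $g_1$ on $[0,\infty)$ with $g_1(s)=4s$ for $s\le1$ and $g_1=5$ for $s\ge2$. Put $g(s)=g_1(s/\ep)$. Choose also a smooth function $\kappa$ with $\kappa=5$ on $[0,1]$, $0\le\kappa'\le\frac{3\pi}2$, and $\kappa(s)\ge\frac{3\pi}2s$, with equality for large $s$. Define the smooth function
\[
H=g(h)\ \text{ on }B,\qquad H=\kappa(|x|^2)\ \text{ outside }B .
\]
For $T\ge0$, define $g_T$ by $g_T'=\min(g',T)$ and $g_T(2\ep)=5$. Define $H_T$ in the same way as $H$, using $g_T$. Then $g_0=5$, and $H_T=H$ for $T\ge4/\ep$. Fix an integer $\Lambda\le C\ep^{-2}$ that is a Lipschitz constant for all $\nabla H_T$. Write $\Phi_T=\Phi_{H_T}$ and $\Phi=\Phi_H$.

\medskip
\noindent\textbf{Step 1.} \emph{The set $\{\Phi<b\}$ is acyclic for every $b>0$.}

Constant orbits and orbits outside $B$ have non-positive action. So a positive critical value of $\Phi_T$ comes from a non-constant orbit $x$ on a level $h=s$ in $B$. There are two cases.

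If $g'(s)\le T$, then $x$ is an orbit of $H$ with the same action. The positive critical values of $\Phi$ lie in a translate $\Sigma$ of the action spectrum of a smooth compactly supported Hamiltonian. This set is compact and nowhere dense \cite[\S5.2]{HZ}.

If $g'(s)>T$, then $x$ is a reparametrized $T$-periodic orbit of $h$, and $g_T(s)=g_T(0)+Ts$. By \eqref{irr}, the corresponding critical value of
\[
\varphi_T=\Phi_T+g_T(0)-Th_0
\]
is irrational.

For $T\le T'$ we have $0\le g_T-g_{T'}\le g_T(0)-g_{T'}(0)$. Therefore
\begin{equation}\label{order}
\Phi_T\le\Phi_{T'},\qquad \varphi_{T'}\le\varphi_T-h_0(T'-T).
\end{equation}

Fix $T_0>0$ and $b_0\in(0,\infty)\setminus\Sigma$, and put $a_0=b_0+g_{T_0}(0)-T_0h_0$. In a small open box around $(T_0,a_0)$, every rational $a$ is a regular value of every $\varphi_T$. For rational $a$ and $T\le T'$ in the box, the inclusion
\begin{equation}\label{incl}
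\{\varphi_T<a\}\subset\{\varphi_{T'}<a\}
\end{equation}
is therefore a homology isomorphism. Indeed, by compactness an interval around $a$ is regular for all parameters in $[T,T']$, and we may apply the sandwich principle in small steps. By direct limits, \eqref{incl} is a homology isomorphism for every $a$ in the box.

For small $\delta>0$, and for $a\le a'\le a+h_0\delta$ near $a_0$, \eqref{order} gives
\[
\{\varphi_{T_0-\delta}<a'\}\subset\{\varphi_{T_0}<a\}\subset\{\varphi_{T_0}<a'\}\subset\{\varphi_{T_0+\delta}<a\}.
\]
So the middle inclusion is a homology isomorphism. It follows that $\{\Phi_T<b\}\subset\{\Phi_T<b'\}$ is a homology isomorphism whenever $[b,b']\subset(0,\infty)\setminus\Sigma$ and $T>0$. The same holds for $T=0$, since $\Phi_0$ has no positive critical values.

One more application of the sandwich principle shows that, for $b\in(0,\infty)\setminus\Sigma$, the homology of $\{\Phi_T<b\}$ is locally constant in $T$. At $T=0$ it is the homology of $V$. This proves Step 1 for $b\notin\Sigma$, and direct limits give the general case.

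\medskip
\noindent\textbf{Step 2.} \emph{Passage to the fixed space.}

Let $\bar H$ be the $\T$-average of $H$. By Lemma \ref{avg}, there is $\delta=C\ep^{19}$ with $|H-\bar H|\le\delta$. The sets $X_b=\{\Phi_{\bar H}<b\}$ are open and $\T$-invariant. For $b>0$, the inclusion $X_b\subset X_{b+2\delta}$ factors through the acyclic set $\{\Phi<b+\delta\}$. Hence
\[
H^*(V,X_{b+2\delta})\longrightarrow H^*(V,X_b)
\]
is zero.

The corresponding map in $\T$-equivariant cohomology therefore raises the filtration of the Serre spectral sequence over $B\T$. The fibre degrees lie between $0$ and $\dim V$, so a composite of $\dim V+1$ such maps vanishes. Now apply the localization theorem \cite[Chapter III]{Hsi}: after the non-zero elements of $H^*(B\T)$ are inverted, the equivariant cohomology of $(V,X_b)$ is that of its fixed pair.

The fixed space $V_W$ consists of the loops of $V$ that lie in $W$. By uniqueness of the saddle point, $\Phi_{\bar H}$ restricts on $V_W$ to $\Phi^W:=\Phi_{H|W}$. Since $\dim V\le C\ep^{-2}$, we have $2\delta(\dim V+1)\le C\ep^{17}$. Thus, for small $\ep$, the inclusion
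\begin{equation}\label{zero}
\{\Phi^W<\ep^{17}\}\subset\{\Phi^W<\ep^{16}\}
\end{equation}
induces zero in reduced homology.

\medskip
\noindent\textbf{Step 3.} \emph{The inclusion \eqref{zero} is non-zero in reduced homology.}

Split $V_W=V^{\le0}\oplus V^+$ according to the sign of the modes. Put $e=e^{2\pi it}w_0$, where $w_0\in W$ is a unit vector, and consider the half-ball
\[
\mathcal D=\{v+se:\ v\in V^{\le0},\ s\ge0,\ \|v+se\|\le R\}.
\]
We have $H\ge0$ and $H\ge\frac{3\pi}2|x|^2-5$. Taking $\xi^+=0$ in \eqref{az} shows that $\Phi^W\le0$ on $\partial\mathcal D$ if $R$ is large.

Let $Q_W$ be the Hessian of $h|_W$ at $0$. Since $iQ_W$ is nilpotent, the skew-symmetric operator $Q_W^{1/2}iQ_W^{1/2}$ is zero. So the range of $Q_W$ is isotropic. In suitable unitary coordinates, the quadratic part $H_2$ of $H|_W$ thus depends only on $\operatorname{Re}w$, and it has size at most $C/\ep$. Multiply $\operatorname{Re}w$ by a small multiple of $\sqrt\ep$ and divide $\operatorname{Im}w$ by the same number. This gives a linear symplectic map $D$ of $W$ with $H_2(Dw)\le|w|^2$ and $\|D\|\le C\ep^{-1/2}$.

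On $\mathcal P=DV^+\subset V_W$ we therefore have $\mathcal A_{H_2}(v)\ge C^{-1}\ep\|v\|^2$. In particular $\mathcal P\cap V^{\le0}=0$, so $\mathcal P$ is a complement of $V^{\le0}$.

From \eqref{grad} and $|\nabla H(x)|\le\Lambda|x|$ we obtain $\|x(v)\|\le2\|v\|$ and $\|x(v)\|_\infty\le C\Lambda\|v\|$. Moreover $|\nabla H-\nabla H_2|\le C\ep^{-3}|w|^2$ on $W$, and $\nabla H_2$ commutes with $\Pi$. Hence
\[
\big\|\nabla\Phi^W(v)-\nabla\mathcal A_{H_2}(v)\big\|
=\big\|\Pi(\nabla H-\nabla H_2)(x(v))\big\|\le C\ep^{-5}\|v\|^2 ,
\]
where gradients are taken on $W$ and $V_W$. Since $\Phi^W(0)=0$, on the sphere $\mathcal S$ of radius $\ep^7$ in $\mathcal P$ we get
\[
\Phi^W\ge C^{-1}\ep^{15}-C\ep^{16}>\ep^{16}.
\]

The sphere $\mathcal S$ meets $\mathcal D$ transversally in exactly one point, which is an interior point. So $\partial\mathcal D$ is not a boundary in $V_W\setminus\mathcal S$, and hence not in $\{\Phi^W<\ep^{16}\}$. But it lies in $\{\Phi^W<\ep^{17}\}$. This contradicts Step 2 and proves Theorem \ref{local}.\qed

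\section{Proof of main results}

\subsection{Proof of Theorem \ref{main}}

We may assume (F). Until the end of this subsection we also assume that $M$ is orientable.

On the unit cotangent bundle, let $\alpha$ be the canonical contact form. Its Reeb field $R$ generates the geodesic flow. The function $J=\alpha(\hat Z)$ is a first integral, and its value on a closed geodesic is the slope. Its maximum on the fibre over $q$ is $F(Z(q))$. Since $dJ=-\iota_{\hat Z}d\alpha$, we have $\hat Z=\ell R$ wherever $J=\ell$.

Fix a point $q$ with $F(Z(q))=\ell$. Then $c_0(t)=\psi^{t/\ell}q$ is a closed geodesic of unit speed and slope $\ell$. Its critical circle $O_0=O(c_0,0)$ lies at level $0$ of $f_\theta$ for every $\theta>0$ with $\theta\ell<A$.

\begin{lemma}\label{top}
There are numbers $\nu_1,\dots,\nu_{n-1}>0$ with the following properties.

{\rm(i)} The linearized Poincar\'e map of $c_0$ over the period $\ell$ is diagonalizable, with eigenvalues $e^{\pm i\nu_j\ell}$.

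{\rm(ii)} If no $\nu_j\theta\ell$ lies in $2\pi\Z$, then $O_0$ is a non-degenerate critical circle of $f_\theta$, of index
\[
i(\theta)=n-1+2\sum_{j=1}^{n-1}\left[\frac{\nu_j\theta\ell}{2\pi}\right].
\]
Its negative bundle has a $G$-invariant orientation.
\end{lemma}

\begin{proof}
Take a small disc $\Delta$ transverse to $\hat Z$, centred on the lift of $c_0$ to the unit cotangent bundle. By (F), we may assume that no other point of $\Delta$ lies on a closed orbit. In particular $J<\ell$ away from the centre. Write $1/J=1/\ell+h$ on $\Delta$.

The invariant contact form $\alpha/J$ has Reeb field $\hat Z$. In the coordinates $(\sigma,x)\mapsto\psi^\sigma x$ it equals $d\sigma+\beta$, where $d\beta$ is symplectic on $\Delta$. The field $R$ preserves this form and pairs with it to $1/J$. Hence
\[
R=X_h+\big(1/\ell+h-\beta(X_h)\big)\partial_\sigma .
\]
So a $T$-periodic orbit $x$ of $X_h$ lifts to a geodesic that closes up after applying $\psi^\theta$, where
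\[
\theta=T\big(1/\ell+h(x)\big)-\int_x\beta .
\]
If $x$ is non-constant, this geodesic is not closed, so $\theta\notin\Q$. By Theorem \ref{local}, $h$ has a non-degenerate minimum. Consequently the maximum of $F(Z)$ along $c_0$ is transversally non-degenerate.

Write normal fields along $c_0$ as $d\psi^{t/\ell}v(t)$. The boundary condition for $\theta$-geodesics says that $v$ has period $T=\theta\ell$. By invariance, the index form on normal fields has constant coefficients:
\[
\int_0^T\big(|\dot v|^2+2\langle\Omega v,\dot v\rangle-\langle\Xi v,v\rangle\big)\,dt ,
\]
with $\Omega$ skew-symmetric and $\Xi$ symmetric. Constant $v$ correspond to variations through orbits of $Z$. So $\Xi$ is a positive multiple of minus the Hessian of $F(Z)$, and $\Xi>0$. Tangential fields contribute only the null direction along $O_0$.

On the Fourier mode of frequency $\nu>0$, the index form is a positive multiple of the Hermitian form
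\[
\nu\pm2i\Omega-\Xi/\nu ,
\]
the sign being a matter of convention. This form is strictly increasing in $\nu$, and passes from negative definite to positive definite. It therefore degenerates at exactly $n-1$ values $\nu_j$, counted with the dimension of the kernel. Its index at $\nu$ is $\#\{j:\nu_j>\nu\}$. The kernels and their conjugates give $2n-2$ independent Jacobi fields $e^{\pm i\nu_jt}v_j^\pm$, which proves (i). Adding the constant mode and the modes $\nu\in\frac{2\pi}T\Z$, $\nu>0$, gives the index in (ii).

The stabilizer of a point of $O_0$ is the product of $\Z_p$ and a finite subgroup of $S^1$. The first factor has odd order, so it preserves orientations. The second acts complex linearly on the non-constant modes. It also preserves the orientation of the constant modes, because $M$ is orientable.
\end{proof}

The next proposition converts a jump of $i(\theta)$ into closed geodesics.

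\begin{proposition}\label{jump}
Let $\theta_0>0$, and suppose that exactly $l\ge1$ of the numbers $\nu_j\theta_0\ell$ lie in $2\pi\Z$. Then $\theta_0\notin\Q$. Moreover there are $l$ prime closed geodesics $c$ with pairwise distinct slopes $J(c)<\ell$, each of which has an irrational eigenvalue and satisfies
\begin{equation}\label{comm}
\frac{L(c)}{\ell-J(c)}\in\Q\,\theta_0 .
\end{equation}
\end{proposition}

\begin{proof}
Put $T_0=\theta_0\ell$ and $A=T_0+1$. Consider the finitely many pairs $(c,m)$ with
\begin{equation}\label{through}
J(c)\theta_0+mL(c)=T_0 .
\end{equation}
On their circles we have
\begin{equation}\label{level}
f_\theta=(J-\ell)(\theta-\theta_0).
\end{equation}
If $J<\ell$, then \eqref{through} implies \eqref{comm}. Also $J=kL=T_0k/(k\theta_0+m)$. So two of these circles have the same slope if and only if their vectors $(m,k)$ are proportional. Choose $p$ so large that these vectors remain non-zero modulo $p$, and that non-proportional ones remain non-proportional.

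\medskip
\noindent\textbf{Step 1.} \emph{Removal of the isolated circles.}

Among the circles satisfying \eqref{through} with $J<\ell$, consider those that are isolated in the critical set of $f_{\theta_0}$. Take an invariant smooth function $b$ that equals $1$ near them and is supported in neighbourhoods containing no other critical points. For a fixed small $\eta>0$, and for $\theta$ close enough to $\theta_0$, the function $f_\theta+\eta b$ has no critical points where $0<b<1$. The circles just considered now have values near $\eta$. From here on we write $f_\theta$ for $f_\theta+\eta b$. The inequalities \eqref{mono} still hold.

Let $\ell=J_0>J_1>\dots>J_r$ be the slopes of the remaining circles satisfying \eqref{through}. The circles of slopes $J_1,\dots,J_r$ are not isolated at $\theta_0$. By Lemma \ref{res}(ii), it therefore suffices to prove that $r\ge l$.

Choose rational numbers $\theta_-<\theta_0<\theta_+$ very close to $\theta_0$. By Lemma \ref{res}(i), we may assume that none of our circles is resonant at $\theta_\pm$. Put $f_\pm=f_{\theta_\pm}$, $i_\pm=i(\theta_\pm)$ and $\delta=(\ell+\ell')(\theta_+-\theta_-)$. Then
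\begin{equation}\label{pm}
f_+\le f_-\le f_++\delta,\qquad i_+=i_-+2l .
\end{equation}
Since $\theta_\pm$ are rational, the only critical points of $f_\pm$ with values in $[-3\delta,3\delta]$ are our remaining circles. By \eqref{level}, they lie on $r+1$ levels, one for each slope. The slope $J_0$ is at level $0$. The other levels lie in $(0,\delta)$ for $f_-$, and in $(-\delta,0)$ for $f_+$.

For each $s\in\{0,\dots,r\}$, let $\chi_s$ be the class $\chi_O$ of one circle of slope $J_s$. By \eqref{dec} and Lemma \ref{char}, $\chi_s$ annihilates the cohomology of the level of slope $J_s$, and acts injectively on the cohomology of each of the other levels.

\medskip
\noindent\textbf{Step 2.} \emph{Extension of the Thom class.}

Fix $\ep>0$ smaller than the distance from $0$ to the other levels and smaller than $\delta$. By Lemma \ref{top} and \eqref{dec}, the Thom class of $O_0$ defines a non-zero element
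\[
\tau\in C^{i_-}(f_-,O_0)\subset H^{i_-}_G\big(\{f_-<\ep\},\{f_-<0\}\big).
\]
We claim that $\tau$ extends to a class
\[
\tilde\tau\in H^{i_-}_G\big(\{f_-<2\delta\},\{f_-<0\}\big).
\]
Pass the levels one at a time. The cohomology of the pair that contains the levels $0,\dots,s$ is annihilated by $\chi_0\cdots\chi_s$. This product acts injectively on the cohomology of level $s+1$. Hence the connecting homomorphism vanishes, and every class extends across that level.

\medskip
\noindent\textbf{Step 3.} \emph{Comparison with $f_+$.}

By \eqref{pm}, we can restrict $\tilde\tau$ to the pair $(\{f_+<\ep\},\{f_+<-\delta\})$. The product $\chi=\chi_1\cdots\chi_r$ annihilates $H^*_G(\{f_+<0\},\{f_+<-\delta\})$, since this pair contains only the levels $1,\dots,r$. By the exact sequence of the triple, the restriction of $\chi\tilde\tau$ comes from a class
\[
\hat\tau\in H_G^{i_-+2r}\big(\{f_+<\ep\},\{f_+<0\}\big).
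\]

The restriction of $\hat\tau$ to $(\{f_-<\ep\},\{f_-<0\})$ equals $\chi\tau$. Indeed, the two classes agree on $(\{f_-<\ep\},\{f_-<-\delta\})$, and $f_-$ has no critical values in $[-\delta,0)$. Now use the inclusion of pairs
\[
\big(\{f_-<0\}\cup O_0,\{f_-<0\}\big)\subset\big(\{f_+<0\}\cup O_0,\{f_+<0\}\big).
\]
It shows that the component of $\hat\tau$ in $C^*(f_+,O_0)$ restricts to $\chi\tau\in C^*(f_-,O_0)$. This class is non-zero by Lemma \ref{char}(ii). So
\[
C^{i_-+2r}(f_+,O_0)\ne0 .
\]
But $O_0$ is a non-degenerate critical circle of $f_+$ of index $i_+$, so its critical module vanishes in degrees below $i_+$. Hence $i_-+2r\ge i_+=i_-+2l$, that is, $r\ge l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Partition $\nu_1,\dots,\nu_{n-1}$ into classes, two frequencies being in the same class when their ratio is rational. For a class with $l$ members, choose $\theta_0>0$ such that $\nu_j\theta_0\ell\in2\pi\Z$ for all its members. No other frequency has this property. Proposition \ref{jump} gives $l$ prime closed geodesics with distinct slopes less than $\ell$.

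The numbers $\theta_0$ that belong to different classes have irrational ratios. By \eqref{comm}, different classes therefore give different values of $L/(\ell-J)$. Adding $c_0$, we obtain
\[
1+\sum l=n
\]
prime closed geodesics, and their pairs $(J,L)$ are pairwise distinct.

If $M$ is not orientable, apply this to its orientation cover. The cover satisfies (F), and the lift of $Z$ generates a circle action on it. The deck transformation preserves $J$ and $L$. So the $n$ geodesics found on the cover project to $n$ different closed geodesics of $M$.
\end{proof}

\subsection{Proof of Theorem \ref{stab} and Theorem \ref{ell}}

A power of a matrix has an irrational eigenvalue if and only if the matrix does. The same is true of being diagonalizable with only irrational eigenvalues. So we may again work on the orientation cover.

For each frequency $\nu_j$, let $\theta_0$ be the parameter chosen for its class. Then $\nu_j\theta_0\ell/2\pi$ is a positive integer, and $\theta_0\notin\Q$ by Proposition \ref{jump}. Hence $\nu_j\ell/2\pi\notin\Q$. By Lemma \ref{top}(i), $c_0$ is irrationally elliptic. Each of the other $n-1$ geodesics found above has an irrational eigenvalue, by Proposition \ref{jump}. This proves Theorem \ref{stab}.

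The same argument for the reversed action, generated by $-Z$, gives an irrationally elliptic prime closed geodesic of slope $-\ell'<0$ with respect to $Z$. It differs from $c_0$, whose slope is $\ell>0$. This proves Theorem \ref{ell}.\qed

\begin{thebibliography}{DLiW}

\bibitem[AZ]{AZ} H. Amann and E. Zehnder, Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 7 (1980), 539--603.

\bibitem[Ano]{Ano} D. V. Anosov, Geodesics in Finsler geometry, \emph{Proc. ICM (Vancouver, 1974)}, vol. 2, 293--297.

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, The Yang--Mills equations over Riemann surfaces, \emph{Philos. Trans. Roy. Soc. London Ser. A} 308 (1983), 523--615.

\bibitem[BaL]{BaL} V. Bangert and Y. Long, The existence of two closed geodesics on every Finsler 2-sphere, \emph{Math. Ann.} 346 (2010), 335--366.

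\bibitem[Cha]{Cha} K.-C. Chang, \emph{Infinite Dimensional Morse Theory and Multiple Solution Problems}, Birkh\"auser, 1993.

\bibitem[CS]{CS} T. Chang and T. Skjelbred, The topological Schur lemma and related results, \emph{Ann. of Math.} 100 (1974), 307--321.

\bibitem[CDZ]{CDZ} Z. Chen, S. Deng and H. Zhang, Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces, arXiv:2610.21054.

\bibitem[CGG]{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

\bibitem[DD]{DD} G. Dong and H. Duan, Multiplicity and non-hyperbolicity of closed geodesics on pinched Finsler spheres, arXiv:2611.39404.

\bibitem[DLiW]{DLiW} H. Duan, H. Liu and W. Wang, The second closed geodesic on Finsler manifolds with $\Z_2$ fundamental group, arXiv:2610.25253.

\bibitem[DL]{DL} H. Duan and Y. Long, The index growth and multiplicity of closed geodesics, \emph{J. Funct. Anal.} 259 (2010), 1850--1913.

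\bibitem[DLW]{DLW} H. Duan, Y. Long and W. Wang, The enhanced common index jump theorem for symplectic paths and non-hyperbolic closed geodesics on Finsler manifolds, \emph{Calc. Var. Partial Differential Equations} 55 (2016), Art. 145.

\bibitem[DX]{DX} H. Duan and D. Xie, On the minimal number of closed geodesics on positively curved Finsler spheres, arXiv preprint, 2024.

\bibitem[FR]{FR} E. R. Fadell and P. H. Rabinowitz, Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems, \emph{Invent. Math.} 45 (1978), 139--174.

\bibitem[Gin]{Gin} V. L. Ginzburg, The Conley conjecture, \emph{Ann. of Math.} 172 (2010), 1127--1180.

\bibitem[GNT]{GNT} O. Goertsches, H. Nozawa and D. T\"oben, Equivariant cohomology of $K$-contact manifolds, \emph{Math. Ann.} 354 (2012), 1555--1582.

\bibitem[Gro]{Gro} K. Grove, Isometry-invariant geodesics, \emph{Topology} 13 (1974), 281--292.

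\bibitem[Hin]{Hin} N. Hingston, On the growth of the number of closed geodesics on the two-sphere, \emph{Internat. Math. Res. Notices} 1993, no. 9, 253--262.

\bibitem[HZ]{HZ} H. Hofer and E. Zehnder, \emph{Symplectic Invariants and Hamiltonian Dynamics}, Birkh\"auser, 1994.

\bibitem[Hsi]{Hsi} W.-Y. Hsiang, \emph{Cohomology Theory of Topological Transformation Groups}, Springer, 1975.

\bibitem[Kat]{Kat} A. B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \emph{Math. USSR-Izv.} 7 (1973), 535--571.

\bibitem[Kru]{Kru} M. Kruskal, Asymptotic theory of Hamiltonian and other systems with all solutions nearly periodic, \emph{J. Math. Phys.} 3 (1962), 806--828.

\bibitem[LD]{LD} Y. Long and H. Duan, Multiple closed geodesics on 3-spheres, \emph{Adv. Math.} 221 (2009), 1757--1803.

\bibitem[MT]{MT} V. S. Matveev and M. Troyanov, The Binet--Legendre metric in Finsler geometry, \emph{Geom. Topol.} 16 (2012), 2135--2170.

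\bibitem[OAI]{OAI} OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint, 2026, github.com/openai/math.

\bibitem[Rad]{Rad} H.-B. Rademacher, \emph{Morse-Theorie und geschlossene Geod\"atische}, Bonner Math. Schriften 229, 1992.

\bibitem[Ruk]{Ruk} P. Rukimbira, Topology and closed characteristics of $K$-contact manifolds, \emph{Bull. Belg. Math. Soc. Simon Stevin} 2 (1995), 349--356.

\bibitem[She]{She} E. Shelukhin, On the Hofer--Zehnder conjecture, \emph{Ann. of Math.} 195 (2022), 775--839.

\bibitem[Wan]{Wan} W. Wang, On a conjecture of Anosov, \emph{Adv. Math.} 230 (2012), 1597--1617.

\bibitem[Xu]{Xu} M. Xu, Finsler spheres with constant flag curvature and finite orbits of prime closed geodesics, \emph{Pacific J. Math.} 302 (2019), 353--370.

\bibitem[Zil]{Zil} W. Ziller, Geometry of the Katok examples, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 135--157.

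\end{thebibliography}

\end{document}
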